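\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Emb}{\mathcal{E}}
\newcommand{\Av}{\mathsf{E}}
\newcommand{\Sch}{\mathscr{S}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\BHT}{BHT}
\DeclareMathOperator{\BHF}{BHF}
\DeclareMathOperator{\pv}{p.v.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The bilinear Hilbert transform on noncommutative $L^p$ spaces]{Modulation invariant Carleson embeddings and the bilinear Hilbert transform on all reflexive noncommutative $L^p$ spaces}
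\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bilinear Hilbert transform, time-frequency analysis, Schatten classes, outer Lebesgue spaces, completely bounded multipliers}

\begin{abstract}
We show that the bilinear Hilbert transform of a scalar function and an $L^s(\M)$-valued function satisfies $L^q$ bounds and sparse domination for every $s\in(1,\infty)$, with the exponents familiar from the $\ell^s$-valued theory. Even for Schatten classes, such bounds were previously available only for $4/3<s<4$. The proof uses modulation invariant Carleson embeddings in which wave packet coefficients are measured in Hilbertian norms that vary over the phase plane. The same embeddings show that functions of bounded $2$-variation are completely bounded Fourier multipliers on $L^s(\R)$ for all $s\in(1,\infty)$.
\end{abstract}

\maketitle

\section{Introduction}

The bilinear Hilbert transform sends a pair of Schwartz functions $f,g$ to
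\[
\BHT(f,g)(x):=\pv\int_\R f(x-t)g(x+t)\,\frac{\mathrm{d}t}{t}.
\]
By the theorem of Lacey and Thiele \cite{LT97,LT99}, it maps $L^{q_0}\times L^{q_1}$ to $L^q$ whenever $q_0,q_1\in(1,\infty]$ and $1/q=1/q_0+1/q_1\in(0,3/2)$. In the approach of Do and Thiele \cite{DT}, the dual trilinear form becomes an integral of three wave packet transforms over the extended phase plane $\XX:=\R\times\R\times(0,\infty)$. Each transform is then placed in an outer-$L^p$ space by a modulation invariant Carleson embedding.

The most basic vector-valued question about this operator arises when $f$ takes values in a Banach space $X$ and $g$ remains scalar. Dualising leads to the \emph{duality form} on $X\times X^*\times\C$. For $X=\ell^s$ the first bounds are due to Silva \cite{Sil}, for $4/3<s<4$. Benea and Muscalu \cite{BM} reached all $s\in(1,\infty)$, and Culiuc, Di Plinio, and Ou \cite{CDO} gave a proof by sparse domination. These arguments use the lattice structure of $\ell^s$.

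Without a lattice structure, the known results concern triples of UMD spaces that are $r_u$-Hilbertian, that is, complex interpolation spaces with weight $2/r_u$ on a Hilbert space, where
\[
\frac1{r_0}+\frac1{r_1}+\frac1{r_2}>1 .
\]
This condition appears for Walsh models in the work of Hyt\"onen, Lacey, and Parissis \cite{HLP} and of Amenta and Uraltsev \cite{AU1}, and on the real line in \cite{AU2,DLMV}. For the duality form it reads $r<4$. Thus among the Schatten classes $\mathcal C^s$, which are the main examples for this theory, only those with $4/3<s<4$ are covered. Whether the hypothesis can be weakened is left open in \cite{DLMV}. For Carleson's theorem the interpolation hypothesis has recently been removed \cite{CJOW,DP}, but there any finite orthogonality exponent suffices. For the bilinear Hilbert transform its value matters, and the Hausdorff--Young exponent $\max(s,s')$ of $\mathcal C^s$ cannot be improved.

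We remove the restriction on $s$. Let $\M$ be a von Neumann algebra with a normal semifinite faithful trace $\tau$. A special case of our results is that
\begin{equation}\label{eq:special}
\|\BHT(f,g)\|_{L^q(\R;L^s(\M))}\lesssim\|f\|_{L^q(\R;L^s(\M))}\|g\|_{L^\infty(\R)}
\end{equation}
for all $q,s\in(1,\infty)$ with $|1/q-1/s|<1/2$. Taking $q=s$, the operator $\BHT(\cdot,g)$ is completely bounded on every $L^s(\R)$, $1<s<\infty$.

The main idea is to avoid taking the $L^s(\M)$-norm of a wave packet coefficient. Suppose that $\tau$ is finite and $1<s\le2$. For positive invertible $A\in\M$, let $L_A$ and $R_A$ denote left and right multiplication by $A$ on $L^2(\M)$, and consider the mutually dual Hilbertian norms
\[
|V|_A^2:=\big\langle(L_A^{2-s}+R_A^{2-s})^{-1}V,V\big\rangle,\qquad
|H|_{A,*}^2:=\tau\big(A^{2-s}(H^*H+HH^*)\big).
\]
Given a positive function $f$, we use at $(y,\eta,t)\in\XX$ the norms associated with its regularised Poisson extension
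\begin{equation}\label{eq:A}
A(y,t):=P_t*f(y)+\tau(1)^{-1/s}1 .
\end{equation}
These norms do not depend on the frequency $\eta$, so they are compatible with orthogonality between different trees.

In the following embedding theorem, $\Emb_u$ is a wave packet transform, $\Omega\subset\XX$ is a stopping region, and the $Y^p$-norm is the largest $L^p$-average over a stopping interval. These objects, and forests, are defined in Section \ref{sec:tf}. The size $S_u$ and Carleson weights are defined in Section \ref{sec:outer}.

\begin{thm}\label{thm:emb}
Let $\tau$ be finite and $s\in(1,2)$. Let $f$ be a positive simple function with $\|f\|_{Y^1(L^s(\M))}\le1$, and define $A$ by \eqref{eq:A}.
\begin{itemize}
\item We have
\begin{equation}\label{eq:emb1}
\big\|\1_\Omega\,|\Emb_u[f]|_A\big\|_{S_u}\lesssim1 .
\end{equation}
\item Let $p\in[1,2]$, and let $h$ be simple with $\|h\|_{Y^p(L^{s'}(\M))}\le1$. Let $\FF$ be a forest of multiplicity $K$ over $I_0$, and let $w$ be a compactly supported $u$-Carleson weight vanishing outside $\FF\cap\Omega$. Then for all $\eps>0$,
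\begin{equation}\label{eq:emb2}
\int_\XX w\,|\Emb_u[h]|_{A,*}^2\lesssim K^{2/p-1+\eps}|I_0| .
\end{equation}
\end{itemize}
\end{thm}

To state the consequences, fix $s\in(1,\infty)$ and distinct $\beta_0,\beta_1,\beta_2\in\R$, and put
\[
(X_0,X_1,X_2):=(L^s(\M),L^{s'}(\M),\C),\qquad(s_0,s_1,s_2):=(s,s',\infty).
\]
For $f_u\in\Sch(\R;X_u)$ let
\[
\BHF(f_0,f_1,f_2):=\pv\int_\R\int_\R\tau\big(f_0(x-\beta_0t)f_1(x-\beta_1t)\big)f_2(x-\beta_2t)\dd x\,\frac{\mathrm{d}t}{t}.
\]
For $\{u,v,w\}=\{0,1,2\}$, let $B_w(f_u,f_v)$ be the $X_w^*$-valued function whose pairing with $f_w$ is this form. If $\beta=(1,0,-1)$, then $B_1=\BHT$. Our main result is the following.

\begin{thm}\label{thm:Lq}
Let $s\in(1,\infty)$. Let $1/q_0,1/q_1,1/q_2\in(-\infty,1)$ have sum $1$ and satisfy
\begin{equation}\label{eq:range}
\sum_{j=0}^2\max\Big(\frac1{q_j},\frac1{s_j},\frac12\Big)<2 .
\end{equation}
If $\{u,v,w\}=\{0,1,2\}$, $q_u,q_v\in(1,\infty]$, and $1/q:=1/q_u+1/q_v$, then
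\[
\|B_w(f_u,f_v)\|_{L^q(\R;X_w^*)}\lesssim\|f_u\|_{L^{q_u}(\R;X_u)}\|f_v\|_{L^{q_v}(\R;X_v)}
\]
for all Schwartz functions $f_u,f_v$, with a constant independent of $\M$.
\end{thm}

Condition \eqref{eq:range} is the one obtained for $\ell^s$ in \cite{BM,CDO}. For $s=2$ it gives the Lacey--Thiele range, and for $q_2=\infty$ it gives \eqref{eq:special}. For every $s$ it allows some $q<1$, which for the duality form required $3/2<s<3$ in \cite{DLMV}.

Theorem \ref{thm:Lq} comes from a sparse bound. Write $\langle f\rangle_{I,p}:=(|I|^{-1}\int_I\|f\|^p)^{1/p}$ and
\[
M_{\vec p}(f_0,f_1,f_2)(x):=\sup_{I\ni x}\prod_{u=0}^2\langle f_u\rangle_{I,p_u}.
\]

\begin{thm}\label{thm:sparse}
Let $s,p_0,p_1,p_2\in(1,\infty)$ satisfy $\sum_u1/\min(p_u,s_u,2)<2$. Then
\[
|\BHF(f_0,f_1,f_2)|\lesssim\int_\R M_{\vec p}(f_0,f_1,f_2)\qquad\forall f_u\in\Sch(\R;X_u).
\]
\end{thm}

The right hand side is comparable to the supremum of $\sum_{I\in\mathcal G}|I|\prod_u\langle f_u\rangle_{I,p_u}$ over sparse collections $\mathcal G$; see for instance \cite{Nie}.

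The embeddings also have a linear consequence. Let $\|m\|_{V^r}$ denote the sum of $\sup|m|$ and the $r$-variation of $m\colon\R\to\C$ over the whole line.

\begin{thm}\label{thm:mult}
Let $q,s\in(1,\infty)$ and $r\in[1,\infty)$ satisfy
\[
\max\big(\tfrac1q,\tfrac1s,\tfrac12\big)-\min\big(\tfrac1q,\tfrac1s,\tfrac12\big)<\tfrac1r .
\]
Then the Fourier multiplier $T_m$ has norm $\lesssim\|m\|_{V^r}$ on $L^q(\R;L^s(\M))$.
\end{thm}

For $q=s$ this is the range $|1/2-1/s|<1/r$ of the scalar theorem of Coifman, Rubio de Francia, and Semmes \cite{CRS}. Interpolation between $r=1$ and $r=\infty$ gives only half of it. The earlier vector-valued versions \cite{HP,ALV} rest on Rubio de Francia's square function inequality, which we do not use.

We make no claim for general UMD spaces, or for three operator-valued functions, and we do not claim that \eqref{eq:range} is optimal. Theorem \ref{thm:mult} assumes a global variation bound, whereas \cite{CRS} needs one only on dyadic blocks.

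Several ideas are borrowed from the scalar theory. That $K$ frequencies should cost only $K^{1/2}$ near $L^1$ is the principle behind the multi-frequency Calder\'on--Zygmund decomposition of Nazarov, Oberlin, and Thiele \cite{NOT}, which was applied to bilinear operators and embeddings in \cite{OT,DO}. The norms $Y^p$ are modelled on those of \cite{CCDO}. On the noncommutative side we use the second derivative of $\tau(A^s)$, as in the convexity inequalities of \cite{BCL,RX}, together with the maximal inequality of \cite{JX,Mei} and Cuculescu's projections \cite{Cuc}.

Sections \ref{sec:tf}, \ref{sec:nc}, and \ref{sec:outer} contain the preliminaries on the phase plane, on $L^s(\M)$, and on outer-$L^p$ spaces. Theorem \ref{thm:emb} is proved in Section \ref{sec:emb}, and Theorems \ref{thm:Lq} and \ref{thm:sparse} in Section \ref{sec:app}. The appendix, Section \ref{sec:mult}, treats multipliers.

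\subsection{Notation}
We write $\|\cdot\|_s$ for the norm of $L^s(\M)$, and refer to \cite{FK,PX} for these spaces. A function is \emph{simple} if it is measurable, compactly supported, and takes finitely many values in $\M$ (or $\C$). For an interval $I$ with centre $c_I$, $RI$ is the concentric interval of length $R|I|$. We put $\phi_t:=t^{-1}\phi(\cdot/t)$ and $\widehat f(\xi):=\int f(x)e^{-ix\xi}\dd x$. The Poisson kernel is $P(x):=\pi^{-1}(1+x^2)^{-1}$, and $P_Ig:=P_{|I|}*g(c_I)$. The uncentred Hardy--Littlewood maximal operator is $M$. Integrals over $\XX$ are with respect to $\mathrm{d}y\dd\eta\dd t$. For positive operators, $a\lesssim b$ means $a\le Cb$. Implicit constants may depend on $\beta$, the wave packets, the exponents, and $\eps$, but never on $\M$, $\tau$, $\Omega$, or $K$.

\section{Time-frequency analysis}\label{sec:tf}

\subsection{Wave packets}
Let $\alpha:=(\beta_1-\beta_2,\beta_2-\beta_0,\beta_0-\beta_1)$. Fix $\Theta\ge10$ and $b\in(0,1/4]$ such that for all $u\ne v$,
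\[
\Theta\ge2|\beta_u|,\qquad\Theta|\alpha_u|\ge1,\qquad b|\alpha_u|\le2^{-8},\qquad2b<|\beta_u-\beta_v| .
\]
A \emph{wave packet} is a Schwartz function whose Fourier transform is supported in $\{|\zeta|<2^{-8}b\min_u|\alpha_u|\}$. Given wave packets $\phi^0,\phi^1,\phi^2$, define
\[
\Emb_u[f](y,\eta,t):=\int_\R f(x)\,e^{i\alpha_u(\eta-\beta_u/t)(y-x)}\phi^u_t(y-x)\dd x .
\]
All our estimates for $\Emb_u$ hold for arbitrary wave packets. The following reduction is standard; compare \cite[\S6]{DT}.

\begin{lem}\label{lem:rep}
For a suitable choice of wave packets,
\[
|\BHF(f_0,f_1,f_2)|\lesssim\int_\R\prod_{u=0}^2\|f_u\|_{X_u}+\int_\XX\big|\tau(\Emb_0[f_0]\Emb_1[f_1])\,\Emb_2[f_2]\big| .
\]
\end{lem}

\begin{proof}
Let $\Gamma:=\{\xi\in\R^3:\sum_u\xi_u=0\}$ and $\gamma_u:=-\alpha_u\beta_u$. Then $\alpha,\gamma\in\Gamma$ and $\beta\cdot\alpha=0$, while $\beta\cdot\gamma$ is a nonzero Vandermonde determinant. So each $\xi\in\Gamma$ is uniquely of the form $\lambda\alpha+\nu\gamma$. Put
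\[
\Lambda_m:=\int_\Gamma m(\xi)\,\tau\big(\widehat f_0(\xi_0)\widehat f_1(\xi_1)\big)\widehat f_2(\xi_2)\dd\xi .
\]
Then $\BHF$ is a multiple of $\Lambda_{\sgn\nu}$, and $\Lambda_1$ is a multiple of $\int\tau(f_0f_1)f_2$. Take $\phi^u=\phi$ for all $u$, where $\widehat\phi\ge0$, $\widehat\phi(0)>0$, and the support of $\widehat\phi$ is so small that $\Psi(r):=\int\prod_u\widehat\phi(v\alpha_u+r\gamma_u)\dd v$ vanishes for $|r|>1/2$. Integrating $\tau(\Emb_0[f_0]\Emb_1[f_1])\Emb_2[f_2]$ in $y$, then $\eta$, then $t$, gives a nonzero multiple of $\Lambda_m$ with $m=\int_0^\infty\Psi(t\nu-1)\dd t/t=c\1_{\nu>0}$, where $c>0$.
\end{proof}

\subsection{Trees, strips, and forests}

\begin{defn}
For a dyadic interval $I$ and $\xi\in\R$, the \emph{strip} over $I$ and the \emph{tree} with top $(I,\xi)$ are
\[
D(I):=I\times\R\times(0,|I|],\qquad T(I,\xi):=\{(y,\eta,t)\in D(I):|t(\eta-\xi)|\le\Theta\}.
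\]
For $T=T(I,\xi)$ we write $I_T:=I$ and $T^u:=\{(y,\eta,t)\in T:|t(\eta-\xi)-\beta_u|\le b\}$. For $K\ge2$, a \emph{forest of multiplicity $K$} over a dyadic interval $I_0$ is a union of countably many trees with $I_T\subset I_0$ and $\sum_T\1_{I_T}\le K$.
\end{defn}

The sets $T^0,T^1,T^2$ are disjoint. The set $T\cap D(L)$ is either empty or a tree over $I_T\cap L$. Hence, for a forest $\FF$ of multiplicity $K$,
\begin{equation}\label{eq:cover}
\text{$\FF\cap D(L)$ is a union of trees with $\textstyle\sum|I_T|\le K|L|$.}
\end{equation}

\subsection{Stopping regions}
Let $E\subset\R$ be an open set of finite measure, possibly empty. The maximal dyadic intervals $J$ with $3J\subset E$ form a partition $\mathcal J$ of $E$. Let $\mathcal I$ be the set of dyadic intervals not contained in any $J\in\mathcal J$, and put $W(I):=I\times\R\times(|I|/2,|I|]$. The \emph{stopping region} of $E$ is
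\[
\Omega:=\XX\setminus\bigcup_{J\in\mathcal J}D(J)=\bigcup_{I\in\mathcal I}W(I).
\]
If $(y,\eta,t)\in\Omega$ and $t'\ge t$, then $(y,\eta,t')\in\Omega$. Let $\Av g$ equal the average of $g$ on each $J\in\mathcal J$, and equal $g$ outside $E$. Define
\[
\|f\|_{Y^p(X)}:=\big\|\Av(\|f\|_X^p)\big\|_{L^\infty}^{1/p}.
\]
The triple of the parent of each $J\in\mathcal J$ meets $\R\setminus E$, so
\begin{equation}\label{eq:Y}
\{M(\|f\|_X^p)>\lambda\}\subset E\quad\Longrightarrow\quad\|f\|_{Y^p(X)}^p\le6\lambda .
\end{equation}
For positive scalar- or operator-valued $g$ we also have
\begin{equation}\label{eq:harnack}
P_t*g(y)\simeq P_t*\Av g(y)\qquad\forall(y,\eta,t)\in\Omega .
\end{equation}
Indeed, suppose that $J\in\mathcal J$ and $\dist(y,J)<|J|/4$. The dyadic interval $J'\ni y$ of length $|J|/4$ then has $3J'\subset3J\subset E$, which forces $t>|J|/4$. So in all cases $|J|\lesssim t+\dist(y,J)$, and $P_t(y-\cdot)$ is comparable to a constant on $J$.

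\section{Analysis in noncommutative $L^p$ spaces}\label{sec:nc}

In this section $\tau$ is finite.

\subsection{Hilbertian norms and convexity}

\begin{lem}\label{lem:norms}
Let $1<s\le2$, and let $A,B\in\M$ be positive and invertible.
\begin{enumerate}
\item $|\tau(VH)|\le|V|_A|H|_{A,*}$ for all $V,H\in\M$.
\item If $B\le\lambda A$ with $\lambda\ge1$, then $|V|_A^2\le\lambda|V|_B^2$.
\item If $V=A^{1/2}CA^{1/2}$, then $|V|_A^2\le\|C\|_\infty^2\tau(A^s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $|H|_{A,*}^2=\langle(L_A^{2-s}+R_A^{2-s})H^*,H^*\rangle$, (1) is the Cauchy--Schwarz inequality. For (2), operator monotonicity gives $B^{2-s}\le\lambda A^{2-s}$. Thus $L_B^{2-s}+R_B^{2-s}\le\lambda(L_A^{2-s}+R_A^{2-s})$, and we take inverses. For (3), apply the inequality $(x^{2-s}+y^{2-s})^{-1}\le(xy)^{(s-2)/2}$ to the commuting operators $L_A,R_A$. This gives $|V|_A\le\|A^{s/4}CA^{s/4}\|_2$, and H\"older's inequality finishes the proof.
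\end{proof}

\begin{lem}\label{lem:subh}
Let $1<s\le2$. Let $U(y,t)$ be a harmonic function on the upper half-plane whose values are positive, invertible, and lie in a finite-dimensional subspace of $\M$. Then $N:=(1+\tau(U^s))^{1/s}$ is smooth and
\[
(s-1)|\partial_yU|_U^2\le N^{2s-1}\Delta N .
\]
\end{lem}

\begin{proof}
Let $k(x,y):=(x^{s-1}-y^{s-1})/(x-y)$. The derivative of $U\mapsto U^{s-1}$ in a self-adjoint direction $V$ is $k(L_U,R_U)V$. For $s<2$ this follows by differentiating $U^{s-1}=c_s\int_0^\infty(1-\lambda(U+\lambda)^{-1})\lambda^{s-2}\dd\lambda$. Put $Q(V,V'):=s\langle k(L_U,R_U)V,V'\rangle$ and $\Psi:=\tau(U^s)$. Then $\partial\Psi=s\tau(U^{s-1}\partial U)$, and since $U$ is harmonic,
\[
\Delta\Psi=Q(\partial_yU,\partial_yU)+Q(\partial_tU,\partial_tU).
\]
As $k(x,y)\ge(s-1)\max(x,y)^{s-2}\ge(s-1)(x^{2-s}+y^{2-s})^{-1}$, the form $Q$ is positive and $\Delta\Psi\ge s(s-1)|\partial_yU|_U^2$. Moreover $Q(U,\partial U)=(s-1)\partial\Psi$ and $Q(U,U)=s(s-1)\Psi$. By Cauchy--Schwarz for $Q$, we get $(s-1)|\nabla\Psi|^2\le s\Psi\Delta\Psi$. Hence
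\[
\Delta N=\frac1s(1+\Psi)^{1/s-2}\Big((1+\Psi)\Delta\Psi-\frac{s-1}{s}|\nabla\Psi|^2\Big)\ge\frac1sN^{1-2s}\Delta\Psi .\qedhere
\]
\end{proof}

\subsection{Majorants}
We use the noncommutative maximal inequality for the Poisson semigroup \cite{JX,Mei}: if $1<r<\infty$ and $g\in L^r(\R;L^r(\M))$ is positive, then there is a positive $a$ in the same space with $\|a\|\lesssim_r\|g\|$ and $P_t*g\le a$ for all $t>0$.

\begin{lem}\label{lem:maj}
Let $1<r<\infty$ and $I_0\in\mathcal I$, and let $g$ be positive with $\|g\|_{Y^1(L^r(\M))}\le1$. There is a positive function $a$ on $I_0$ with $\int_{I_0}\|a\|_r^r\lesssim|I_0|$, such that $P_Ig\le a(y)$ for all $I\in\mathcal I$ contained in $I_0$ and almost all $y\in I$.
\end{lem}

\begin{proof}
By \eqref{eq:harnack}, $P_Ig\lesssim P_{|I|}*\Av g(y)$ for $y\in I$. If $x\notin3I_0$, then $P_{|I|}(y-x)\lesssim P_{|I_0|}(c_{I_0}-x)$. Therefore
\[
P_Ig\lesssim P_{|I|}*(\1_{3I_0}\Av g)(y)+P_{I_0}\Av g .
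\]
Since $\|\Av g\|_r\le1$ almost everywhere, the last term has norm at most $1$, and the maximal inequality applies to the first.
\end{proof}

\subsection{Carleson sequences}
Next is an operator version of a lemma of Garsia \cite{Gar}. We include a proof, in which weak type projections are assembled into a majorant in the spirit of \cite{JX}.

\begin{lem}\label{lem:garsia}
Let $1<r<\infty$. Let $(d_I)$ be a finitely supported family of positive elements of $\M$, indexed by the dyadic subintervals of $I_0$. Suppose that $a\in L^r(I_0;L^r(\M))$ is positive and that $\sum_{I\subset L}|I|d_I\le\int_La$ for every dyadic $L\subset I_0$. Then
\[
\Big\|\sum_Id_I\1_I\Big\|_{L^r(I_0;L^r(\M))}\lesssim\|a\|_{L^r(I_0;L^r(\M))}.
\]
\end{lem}

\begin{proof}
We work in $L^\infty(I_0)\mathbin{\bar\otimes}\M$, with trace $\tilde\tau=\int\otimes\,\tau$ and dyadic conditional expectations $(E_n)_{n\ge0}$. Let $C_n:=\sum_{|I|=2^{-n}|I_0|}d_I\1_I$ and $C:=\sum_nC_n$. The hypothesis says that $E_m\sum_{n\ge m}C_n\le E_ma$. If $(\pi_n)$ is an increasing adapted sequence of projections with supremum $\pi$, and $\pi_{-1}:=0$, it follows that
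\begin{equation}\label{eq:abel}
\sum_n\tilde\tau(C_n\pi_n)=\sum_m\tilde\tau\Big((\pi_m-\pi_{m-1})\sum_{n\ge m}C_n\Big)\le\tilde\tau(a\pi)\le\int_0^{\tilde\tau(\pi)}\mu_x(a)\dd x .
\end{equation}
Here $\mu_x$ denotes the generalised singular numbers \cite{FK}.

Let $Z$ be a projection of trace $\delta>0$, and let $Z_n:=E_nZ$. For each $i\ge1$, Cuculescu's theorem \cite{Cuc} provides a decreasing adapted sequence of projections $(q_n^i)_n$ with $q_n^iZ_nq_n^i\le2^{-i}$ and $\tilde\tau(1-q_n^i)\le2^i\delta$. Put $e_n^0:=1$ and $e_n^j:=\bigwedge_{1\le i\le j}q_n^i$. Then $\|Z_n^{1/2}e_n^j\|_\infty\le2^{-j/2}$, so for every vector $\zeta$,
\[
\|Z_n^{1/2}\zeta\|\le\sum_{j\ge0}2^{-j/2}\|(e_n^j-e_n^{j+1})\zeta\|\le\sum_{j\ge0}2^{-j/2}\|(1-e_n^{j+1})\zeta\| .
\]
With $\kappa:=1/(2r)$, Cauchy--Schwarz yields $Z_n\lesssim\sum_{j\ge1}2^{-j(1-\kappa)}(1-e_n^j)$. For fixed $j$, the projections $1-e_n^j$ are adapted, increasing in $n$, and of trace at most $2^{j+1}\delta$. Writing $a^{**}(x):=x^{-1}\int_0^x\mu(a)$, we obtain from \eqref{eq:abel} that
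\[
\tilde\tau(CZ)=\sum_n\tilde\tau(C_nZ_n)\lesssim\delta\,\Phi(\delta),\qquad\Phi(x):=\sum_{j\ge1}2^{j\kappa}a^{**}(2^{j+1}x).
\]
If $0<\lambda<\mu_x(C)$, then $Z:=\1_{(\lambda,\infty)}(C)$ has trace $\delta>x$, and so $\lambda\lesssim\Phi(\delta)\le\Phi(x)$. Thus $\mu_x(C)\lesssim\Phi(x)$. Finally, $\|\Phi\|_{L^r(0,\infty)}\lesssim\sum_j2^{j(\kappa-1/r)}\|a\|\lesssim\|a\|$ by Hardy's inequality.
\end{proof}

\section{Outer-$L^p$ spaces}\label{sec:outer}

Only scalar outer structures are needed.

\begin{defn}
For a Borel function $F\colon\XX\to\C$, let
\[
\|F\|_{S_u}:=\sup_\XX|F|+\sup_T\Big(\frac1{|I_T|}\int_{T\setminus T^u}|F|^2\Big)^{1/2}.
\]
Let $\mu_u(F>\sigma)$ be the infimum of $\sum_T|I_T|$ over countable families of trees such that $\|\1_{\XX\setminus\bigcup T}F\|_{S_u}\le\sigma$, and put
\[
\|F\|_{L^2S_u}^2:=\int_0^\infty2\sigma\,\mu_u(F>\sigma)\dd\sigma .
\]
A \emph{$u$-Carleson weight} is a Borel function $w\colon\XX\to[0,1]$ with $\int_{T^u}w\le|I_T|$ for all trees $T$.
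\end{defn}

We have $\mu_u(F+F'>\sigma+\sigma')\le\mu_u(F>\sigma)+\mu_u(F'>\sigma')$, so $\|\cdot\|_{L^2S_u}$ satisfies a quasi-triangle inequality. For a $u$-Carleson weight $w$, splitting $T$ into $T^u$ and $T\setminus T^u$ gives
\begin{equation}\label{eq:wtree}
\int_Tw|FF'|\le|I_T|\,\|F\|_{S_u}\|F'\|_{S_u}.
\end{equation}
We use the outer H\"older inequality of \cite{DT} in the following form.

\begin{lem}\label{lem:holder}
Suppose that $\int_T|GFF'|\le|I_T|\|F\|_{S_u}\|F'\|_{S_v}$ for all $T$, $F$, and $F'$. Then $\int_\XX|GFF'|\lesssim\|F\|_{L^2S_u}\|F'\|_{L^2S_v}$.
\end{lem}

\begin{proof}
Assume that both quasinorms are at most $1$. Choose families of trees $\mathcal T_n$, $n\in\mathbb Z$, with unions $U_n$, such that $\sum_n4^n\sum_{T\in\mathcal T_n}|I_T|\lesssim1$ and both functions have size at most $2^n$ outside $U_n$. A point where $F\ne0$ lies in $U_n$ for all very negative $n$. By Borel--Cantelli in the variable $y$, almost every point lies outside $U_n$ for all large $n$. Hence
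\[
\int_\XX|GFF'|\le\sum_n\sum_{T\in\mathcal T_n}\int_{T\setminus U_{n+1}}|GFF'|\le\sum_n4^{n+1}\sum_{T\in\mathcal T_n}|I_T|\lesssim1.\qedhere
\]
\end{proof}

The one substantial result of time-frequency analysis that we quote is the scalar weak type embedding.

\begin{thm}[{\cite[Theorem 5.1]{DT}}]\label{thm:DT}
For all $h\in L^2(\R;\C)$ and $\sigma>0$,
\[
\mu_u(\Emb_u[h]>\sigma)\lesssim\sigma^{-2}\|h\|_{L^2}^2 .
\]
\end{thm}

To match the statement in \cite{DT}, use the frequency variable $\alpha_u(\eta-\beta_u/t)$, and take the parameters called $\alpha,\beta,b$ there to be $1/(\alpha_u\Theta)$, $\beta_u/\Theta$, and $b|\alpha_u|$. Each tent of \cite{DT} is covered by boundedly many trees of comparable length, and each tree lies in a tent of comparable length with the same top frequency.

\section{Proofs of the embedding bounds}\label{sec:emb}

\subsection{The size bound}

\begin{prop}\label{prop:size}
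Let $\tau$ be finite and $1<s\le2$. Let $f$ be positive and simple, and define $A$ by \eqref{eq:A}. Let $\Omega'\subset\XX$ be a Borel set such that $P_{t'}*\|f\|_s(y)\le C_0$ whenever $(y,\eta,t)\in\Omega'$ and $t'\ge t$. Then
\[
\big\|\1_{\Omega'}|\Emb_u[f]|_A\big\|_{S_u}\lesssim_{C_0}1 .
\]
\end{prop}

\begin{proof}
On $\Omega'$ we have $\|A\|_s\le C_0+1$. Since $|\phi^u|\lesssim P$, the real and imaginary parts of $\Emb_u[f]$ lie between $-CA$ and $CA$. Lemma \ref{lem:norms}(3) therefore bounds $|\Emb_u[f]|_A$ on $\Omega'$.

Now let $T=T(I,\xi)$ meet $\Omega'$, and pick $y_0\in I$ with $P_{2|I|}*\|f\|_s(y_0)\le C_0$. On $T\setminus T^u$ write $\eta=\xi+\theta/t$, where $|\theta|\le\Theta$ and $|\theta-\beta_u|>b$. With $\xi':=\alpha_u\xi$,
\[
\Emb_u[f](y,\eta,t)=e^{i\xi'y}\,\psi_t*(e^{-i\xi'\cdot}f)(y),\qquad\psi(x):=e^{i\alpha_u(\theta-\beta_u)x}\phi^u(x).
\]
Moreover,
\[
e^{-i\xi'x}f=(1+\cos\xi'x)f-i(1+\sin\xi'x)f-(1-i)f .
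\]
As $\mathrm{d}\eta=\mathrm{d}\theta/t$, it suffices to show, uniformly in $\theta$, that
\begin{equation}\label{eq:goal}
\iint_Z|\psi_t*g(y)|_{A(y,t)}^2\dd y\,\frac{\mathrm{d}t}{t}\lesssim|I|
\end{equation}
for $g=\rho f$ with a scalar function $0\le\rho\le2$. Here $Z$ is the projection of $T\cap\Omega'$ to the $(y,t)$-plane.

Let $U:=P_t*g+\tau(1)^{-1/s}1$, and let $N$ be as in Lemma \ref{lem:subh}. The function $\widehat\psi$ is supported in a fixed compact subset of $\R\setminus\{0\}$. So $\psi=\kappa*P'$, where $\widehat\kappa(\zeta):=\widehat\psi(\zeta)e^{|\zeta|}/(i\zeta)$, and $\kappa$ is Schwartz uniformly in $\theta$. Thus
\[
\psi_t*g(y)=\int_\R\kappa(v)\,t\,\partial_yU(y-tv,t)\dd v .
\]
Comparing Poisson kernels gives $U(y-tv,t)\lesssim(1+v^2)A(y,t)$. In particular $N(y-tv,t)\lesssim1+v^2$ for $(y,t)\in Z$. By Cauchy--Schwarz, Lemma \ref{lem:norms}(2), and Lemma \ref{lem:subh}, we get on $Z$ that
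\begin{equation}\label{eq:point}
|\psi_t*g(y)|_{A(y,t)}^2\lesssim\int_\R|\kappa(v)|(1+v^2)^4\,t^2\Delta N(y-tv,t)\dd v .
\end{equation}

The nonnegative subharmonic function $N$ has the harmonic majorant $2+P_t*\|g\|_s$. With $z=y+it$ and $z_0=y_0+2i|I|$, the Riesz decomposition gives
\[
\iint\log\Big|\frac{z-\bar z_0}{z-z_0}\Big|\,\Delta N(y,t)\dd y\dd t\le2\pi(2+2C_0).
\]
On the set where $t\le|I|$ and $|y-y_0|\le(1+|v|)|I|$, the logarithm is $\gtrsim t/((1+v^2)|I|)$. Consequently $\iint_Zt\,\Delta N(y-tv,t)\dd y\dd t\lesssim(1+v^2)|I|$. Together with \eqref{eq:point}, this proves \eqref{eq:goal}.
\end{proof}

Take $\M=\C$ and $s=2$, so that $|V|_A=|V|/\sqrt2$. By linearity, homogeneity, and Fatou's lemma, we recover a standard scalar fact: for $h\in L^p(\R;\C)$ with $1\le p<\infty$,
\begin{equation}\label{eq:scalarsize}
\|\1_{\Omega'}\Emb_u[h]\|_{S_u}\lesssim\sup\{P_{t'}*|h|(y):(y,\eta,t)\in\Omega',\ t'\ge t\}.
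\end{equation}

\subsection{A scalar embedding on forests}
The next estimate is a relative of the Bessel inequality with logarithmic loss in \cite{DTT}. Its right hand side is quadratic in $h$, which will let us pass to operators.

\begin{prop}\label{prop:scalar}
Let $\FF$ be a forest of multiplicity $K$, let $p\in[1,2]$, and let $\varrho\ge1$ satisfy $\|\varrho\|_{Y^p}\le2$. Then for all $I\in\mathcal I$ and all simple scalar $h$,
\[
\|\1_{\FF\cap\Omega\cap D(I)}\Emb_u[h]\|_{L^2S_u}^2\lesssim K^{2/p-1+\eps}\,|I|\,P_I\big(|h|^2\varrho^{p-2}\big).
\]
\end{prop}

\begin{proof}
\textbf{Step 1: a bound linear in $K$.}
Let $L$ run over the maximal dyadic intervals contained in $\{M\Av|h|>\sigma\}$. If $(y,\eta,t)\in\Omega\setminus\bigcup_LD(L)$, then $M\Av|h|\le\sigma$ at some point within distance $2t$ of $y$. By \eqref{eq:harnack}, $P_{t'}*|h|(y)\lesssim\sigma$ for all $t'\ge t$. So \eqref{eq:scalarsize} and \eqref{eq:cover} give
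\begin{equation}\label{eq:level}
\mu_u(\1_{\FF\cap\Omega}\Emb_u[h]>C\sigma)\le K|\{M\Av|h|>\sigma\}|,
\end{equation}
and therefore
\begin{equation}\label{eq:B1}
\|\1_{\FF\cap\Omega}\Emb_u[h]\|_{L^2S_u}^2\lesssim K\big\|\Av|h|\big\|_{L^2}^2 .
\end{equation}

\textbf{Step 2: a logarithmic bound.}
Apply Theorem \ref{thm:DT} to $h\1_{\sigma<|h|\le K\sigma}$. To the rest of $h$, apply \eqref{eq:level} with $E=\emptyset$ and $2\sigma$ in place of $\sigma$. By the weak type $(1,1)$ bound for $M$,
\[
\mu_u(\1_\FF\Emb_u[h]>C\sigma)\lesssim\frac1{\sigma^2}\int_{\sigma<|h|\le K\sigma}|h|^2+\frac K\sigma\int_{|h|>K\sigma}|h| .
\]
Integrating against $\sigma\dd\sigma$ yields
\begin{equation}\label{eq:B2}
\|\1_\FF\Emb_u[h]\|_{L^2S_u}^2\lesssim(\log K)\|h\|_{L^2}^2 .
\end{equation}

\textbf{Step 3: the weight.}
Let $h':=h\1_{\varrho\le K^{1/p}}$ and $h'':=h-h'$. Then $|h'|^2\le K^{2/p-1}|h|^2\varrho^{p-2}$, and
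\[
(\Av|h''|)^2\le\Av(|h|^2\varrho^{p-2})\,\Av(\varrho^{2-p}\1_{\varrho>K^{1/p}})\lesssim K^{2/p-2}\,\Av(|h|^2\varrho^{p-2}).
\]
Using \eqref{eq:B2} for $h'$ and \eqref{eq:B1} for $h''$, we find
\begin{equation}\label{eq:Bp}
\|\1_{\FF\cap\Omega}\Emb_u[h]\|_{L^2S_u}^2\lesssim K^{2/p-1}(\log K)\int_\R|h|^2\varrho^{p-2}.
\end{equation}

\textbf{Step 4: localisation.}
Let $R:=3K^{\eps/4}$. Since $\int_{RI}g\lesssim R^2|I|P_Ig$ for $g\ge0$, estimate \eqref{eq:Bp} handles $h\1_{RI}$. On $D(I)$, for any integer $n\ge1$,
\[
|\Emb_u[h\1_{\R\setminus RI}](y,\eta,t)|\lesssim_n\Big(\frac{t}{R|I|}\Big)^nP_I|h| .
\]
So on $D(I)$ this function has size $\lesssim R^{-n}P_I|h|$. By \eqref{eq:cover}, its contribution is $\lesssim KR^{-2n}|I|(P_I|h|)^2$. Take $n\ge2/\eps$, and note that $(P_I|h|)^2\le P_I(|h|^2\varrho^{p-2})P_I(\varrho^p)$, where $P_I(\varrho^p)\lesssim1$ by \eqref{eq:harnack}.
\end{proof}

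\subsection{The operator-valued embeddings}

\begin{proof}[Proof of Theorem \ref{thm:emb}]
The bound \eqref{eq:emb1} follows from Proposition \ref{prop:size} and \eqref{eq:harnack}.

For \eqref{eq:emb2} we may assume that $I_0\in\mathcal I$, since otherwise $w=0$. Put $r:=s'/2>1$, $B:=K^{2/p-1+\eps}$, $H:=\Emb_u[h]$, and
\[
\varrho:=1+\|h\|_{s'},\qquad g:=(h^*h+hh^*)\varrho^{p-2},\qquad d_I:=\frac1{|I|}\int_{W(I)}w\,(H^*H+HH^*).
\]
Then $\|g(x)\|_r\le2\varrho(x)^p$, so $\|g\|_{Y^1(L^r(\M))}\lesssim1$. Only finitely many $d_I$ are nonzero, and these have $I\in\mathcal I$ and $I\subset I_0$.

Let $L\in\mathcal I$. By \eqref{eq:wtree}, Lemma \ref{lem:holder}, and Proposition \ref{prop:scalar},
\[
\int_{D(L)}w|\Emb_u[k]|^2\lesssim B|L|\,P_L(|k|^2\varrho^{p-2})
\]
for every simple scalar $k$. Fix a vector $\zeta$ in the Hilbert space on which $\M$ acts, and an orthonormal basis $(e_i)$ of the finite-dimensional span of the vectors $h(x)\zeta$ and $h(x)^*\zeta$. Apply the last inequality to $k=\langle h\zeta,e_i\rangle$ and to $k=\langle he_i,\zeta\rangle$, and sum over $i$. As $\zeta$ is arbitrary, we obtain the operator inequality
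\[
\sum_{I\subset L}|I|d_I\lesssim B|L|\,P_Lg .
\]
For $L\notin\mathcal I$ the left hand side vanishes. Lemmas \ref{lem:maj} and \ref{lem:garsia} now show that $d:=\sum_Id_I\1_I$ has norm $\lesssim B|I_0|^{1/r}$ in $L^r(I_0;L^r(\M))$.

Finally, apply Lemma \ref{lem:maj} to $f$ with exponent $s$, and add the constant $\tau(1)^{-1/s}1$ to the majorant. This gives $a$ with $\int_{I_0}\|a\|_s^s\lesssim|I_0|$, such that $A\lesssim a(x)$ on $W(I)$ for almost all $x\in I$, whenever $I\in\mathcal I$ and $I\subset I_0$. We use the operator monotonicity of $A\mapsto A^{2-s}$, and then H\"older's inequality with $(2-s)/s+1/r=1$:
\[
\int_\XX w|H|_{A,*}^2\lesssim\int_{I_0}\tau\big(a(x)^{2-s}d(x)\big)\dd x\lesssim|I_0|^{(2-s)/s}\,B|I_0|^{1/r}=B|I_0| .\qedhere
\]
\end{proof}

\section{Applications to the trilinear form}\label{sec:app}

Exchanging the indices $0$ and $1$ if necessary, we assume in Sections \ref{sec:forest} and \ref{sec:sparse} that
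\begin{equation}\label{eq:exps}
1<p_0<s\le2,\qquad1<p_1<2 .
\end{equation}

\subsection{The forest estimate}\label{sec:forest}

\begin{defn}
A bounded Borel function $G\colon\XX\to\C$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(G1)] $\int_T|GF_0F_1|\le3|I_T|\|F_0\|_{S_0}\|F_1\|_{S_1}$ for all $T$, $F_0$, and $F_1$.
\item[(G2)] If $\|F\|_{S_0}\le1$, then $|GF|\le kw^{1/2}$ for some $1$-Carleson weight $w$ and some $k\ge0$ with $\int_Tk^2\le4|I_T|$ for all $T$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:adm}
If $\|G\|_{S_2}\le1$, then $G$ is admissible.
\end{lem}

\begin{proof}
Recall that the sets $T^u$ are disjoint. For (G1), bound $F_0$ by its supremum on $T^0$, $F_1$ on $T^1$, and $G$ on the rest of $T$. In each case apply Cauchy--Schwarz to the other two factors. For (G2), take $w:=\frac12\max(|F|,|G|)^2$ and $k:=\sqrt2\min(|F|,|G|)$. Both $|F|^2$ and $|G|^2$ have integral at most $|I_T|$ over $T^1$, and $\int_Tk^2\le2\int_{T\setminus T^0}|F|^2+2\int_{T^0}|G|^2$.
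\end{proof}

\begin{prop}\label{prop:forest}
Assume \eqref{eq:exps}. Let $\FF$ be a forest of multiplicity $K$ over $I_0$. Let $G$ be admissible, compactly supported, and zero outside $\FF\cap\Omega$. Then for all $f_u\in L^{p_u}(\R;X_u)$,
\begin{equation}\label{eq:forest}
\int_\XX\big|G\,\tau(\Emb_0[f_0]\Emb_1[f_1])\big|\lesssim K^{\frac1{p_0}+\frac1{p_1}-1+\eps}|I_0|\,\|f_0\|_{Y^{p_0}(X_0)}\|f_1\|_{Y^{p_1}(X_1)} .
\end{equation}
\end{prop}

\begin{proof}
Assume that $I_0\in\mathcal I$ and that both $Y$-norms are at most $1$. Each $f_u$ is an almost everywhere limit of simple functions of pointwise no larger norm, whose values have supports of finite trace. By Fatou's lemma we may thus assume that the $f_u$ are simple and, passing to a corner $e\M e$, that $\tau$ is finite. We prove \eqref{eq:forest} at two endpoints and interpolate.

\textbf{Endpoint 1: $1<s<2$ and $p_0=1$.}
Splitting $f_0$ into four parts, we may assume that it is positive. Define $A$ from $f_0$ by \eqref{eq:A}. By \eqref{eq:emb1} and (G2), $|G|\,|\Emb_0[f_0]|_A\lesssim kw^{1/2}$, where we may take $k$ and $w$ to vanish wherever $G$ does. Summing over the trees of $\FF$ gives $\int_\XX k^2\lesssim K|I_0|$. By Lemma \ref{lem:norms}(1) and \eqref{eq:emb2}, the left hand side of \eqref{eq:forest} is at most a constant times
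\[
\Big(\int_\XX k^2\Big)^{1/2}\Big(\int_\XX w|\Emb_1[f_1]|_{A,*}^2\Big)^{1/2}\lesssim K^{1/p_1+\eps}|I_0| .
\]

\textbf{Endpoint 2: $s=p_0=2$.}
Let $\gamma_0,\gamma_1$ be independent standard complex Gaussian linear functionals on a finite-dimensional subspace of $L^2(\M)$ containing the values of $f_0$ and $f_1$. Then $|\tau(VH)|\le\|V\|_2\|H\|_2\simeq\mathbb E|\gamma_0(V)\gamma_1(H)|$. Put $\varrho_u:=1+\|f_u\|_2$. By (G1), Lemma \ref{lem:holder}, and Proposition \ref{prop:scalar}, the left hand side of \eqref{eq:forest} is at most a constant times
\[
\prod_{u=0}^1\Big(K^{2/p_u-1+\eps}|I_0|\;\mathbb E\,P_{I_0}\big(|\gamma_u(f_u)|^2\varrho_u^{p_u-2}\big)\Big)^{1/2}.
\]
Each expectation is at most $P_{I_0}(\varrho_u^{p_u})\lesssim1$, so the bound is $K^{1/p_1-1/2+\eps}|I_0|$. The same argument proves \eqref{eq:forest} for $s=2$ and any $p_0\in[1,2]$.

\textbf{Interpolation.}
Let $1<p_0<s<2$. Put $\theta:=2/p_0'\in(0,1)$, and define $\tilde s$ by $1/s=(1-\theta)/\tilde s+\theta/2$. The inequalities $p_0<s<2$ give $1<\tilde s<2$. Let $1/s(z):=(1-z)/\tilde s+z/2$. On the support of $f_u$ write $f_u=\rho_uv_ua_u$, where $\rho_u=\|f_u\|_{X_u}$ and $v_ua_u$ is a polar decomposition. Set
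\[
f_{0,z}:=\rho_0^{p_0(1-z/2)}v_0a_0^{s/s(z)},\qquad f_{1,z}:=\rho_1v_1a_1^{s'(1-1/s(z))},
\]
so that $f_{u,\theta}=f_u$. If $\operatorname{Re}z=0$, then $\|f_{0,z}\|_{\tilde s}=\rho_0^{p_0}$ and $\|f_{1,z}\|_{\tilde s'}=\rho_1$. If $\operatorname{Re}z=1$, then $\|f_{0,z}\|_2^2=\rho_0^{p_0}$ and $\|f_{1,z}\|_2=\rho_1$. Multiplying $G$ by a unimodular function, we may drop the absolute values in \eqref{eq:forest}. The function $z\mapsto\int G\,\tau(\Emb_0[f_{0,z}]\Emb_1[f_{1,z}])$ is bounded and holomorphic on the closed strip $0\le\operatorname{Re}z\le1$. By the two endpoints and the three lines lemma, its value at $\theta$ is $O(K^{1/p_1-\theta/2+\eps}|I_0|)$. Since $\theta/2=1-1/p_0$, this is \eqref{eq:forest}.
\end{proof}

\subsection{Sparse domination}\label{sec:sparse}

\begin{prop}\label{prop:local}
Assume \eqref{eq:exps}, $1<p_2<2$, and $\sum_u1/p_u<2$. Let $\delta\in(0,1)$, let $I_0$ be dyadic, and suppose that $\int_\R\|f_u\|_{X_u}^{p_u}\le|I_0|$ for each $u$. Then there are disjoint dyadic intervals $J\subset I_0$, of total length at most $\delta|I_0|$, such that
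\[
\int_{D(I_0)\setminus\bigcup_JD(J)}\big|\tau(\Emb_0[f_0]\Emb_1[f_1])\,\Emb_2[f_2]\big|\lesssim_\delta|I_0| .
\]
\end{prop}

\begin{proof}
Since $1/p_0+1/p_1-1<1/p_2'$, we can fix $\eps>0$ with
\begin{equation}\label{eq:eps}
(p_2'+\eps)\Big(\frac1{p_0}+\frac1{p_1}-1+\eps\Big)<1 .
\end{equation}
For $n\ge1$ let $g_n:=f_2\1_{|f_2|\le2^{n/(p_2-1)}}$. Theorem \ref{thm:DT} provides a family $\mathcal T_n$ of trees in $D(I_0)$ such that $\Emb_2[g_n]$ has size at most $2^{-n}$ on the rest of $D(I_0)$, and
\[
\sum_{T\in\mathcal T_n}|I_T|\lesssim4^n\|g_n\|_{L^2}^2\le2^{np_2'}|I_0| .
\]
Let $N_n:=\sum_{T\in\mathcal T_n}\1_{I_T}$. For a large constant $\lambda$, put $K_n:=\lambda2^{n(p_2'+\eps)}$ and
\[
E_1:=\bigcup_{n\ge1}\{N_n>K_n\},\qquad E:=\{M\1_{E_1}>1/4\}\cup\bigcup_{u=0}^2\{M(\|f_u\|_{X_u}^{p_u})>\lambda\}.
\]
Then $|E|\lesssim|I_0|/\lambda$, and we fix $\lambda$ so that $|E|\le\delta|I_0|$. We use the stopping region $\Omega$ of $E$, and select those $J\in\mathcal J$ that lie in $I_0$. By \eqref{eq:Y}, $\|f_u\|_{Y^{p_u}}\lesssim1$, and hence $\|f_2-g_n\|_{Y^1}\lesssim2^{-n}$.

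If $I_T\subset E_1$, then $3I_T\subset E$, and $T$ does not meet $\Omega$. Let $\FF_n$ be the union of the other trees in $\mathcal T_n$, and let $\FF_0:=\emptyset$. The forest $\FF_n$ has multiplicity $K_n$. Indeed, among finitely many of its top intervals through one point, the smallest contains a point outside $E_1$, and that point lies in all of them.

Let $\KK\subset\XX$ be compact, and put $G:=\1_{\KK\cap\Omega\cap D(I_0)}\Emb_2[f_2]$. Apply \eqref{eq:scalarsize} and \eqref{eq:harnack} to $f_2-g_n$, or to $f_2$ when $n=0$. This gives $\|\1_{\XX\setminus\FF_n}G\|_{S_2}\lesssim2^{-n}$ for all $n\ge0$. In particular $G$ vanishes outside $\bigcup_n\FF_n$, so $|G|\le\sum_{n\ge1}\1_{\FF_n\setminus\FF_{n-1}}|G|$. By Lemma \ref{lem:adm}, the $n$th term is $O(2^{-n})$ times an admissible function. Proposition \ref{prop:forest} and \eqref{eq:eps} yield
\[
\int_\XX\big|G\,\tau(\Emb_0[f_0]\Emb_1[f_1])\big|\lesssim\sum_{n\ge1}2^{-n}K_n^{\frac1{p_0}+\frac1{p_1}-1+\eps}|I_0|\lesssim|I_0| .
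\]
It remains to let $\KK$ exhaust $\XX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
After decreasing the exponents, we may assume that they satisfy the hypotheses of Proposition \ref{prop:local}. For a dyadic interval $I$ let
\[
\omega_I(x):=\big(1+(x-c_I)^2/|I|^2\big)^2,\qquad\lambda_u(I):=|I|^{-1/p_u}\|f_u/\omega_I\|_{L^{p_u}(\R;X_u)} .
\]
Expanding the polynomial $\omega_I$ about $y$ gives
\[
\Emb_u[f_u](y,\eta,t)=\sum_{j=0}^4\frac{(-t)^j\omega_I^{(j)}(y)}{j!}\,\Emb_u^j[f_u/\omega_I](y,\eta,t),
\]
where $\Emb_u^j$ is defined with the wave packet $x^j\phi^u(x)$. The coefficients are bounded on $D(I)$. Apply Proposition \ref{prop:local}, with $\delta=1/250$, to each of the $125$ resulting triples, and keep the maximal selected intervals. These form a family $\mathcal J(I)$ of total length at most $|I|/2$, and
\begin{equation}\label{eq:step}
\int_{D(I)\setminus\bigcup_{J\in\mathcal J(I)}D(J)}\big|\tau(\Emb_0[f_0]\Emb_1[f_1])\,\Emb_2[f_2]\big|\lesssim|I|\prod_{u=0}^2\lambda_u(I).
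\end{equation}
We have $\lambda_u(I)\lesssim\sum_{l\ge0}2^{-3l}\langle f_u\rangle_{2^lI,p_u}$. If $l=\max_ul_u$, then
\[
\prod_u2^{-3l_u}\langle f_u\rangle_{2^{l_u}I,p_u}\le\prod_u2^{l-4l_u}\langle f_u\rangle_{2^lI,p_u}\le2^{-l_0-l_1-l_2}\inf_IM_{\vec p}(f_0,f_1,f_2).
\]
So the right hand side of \eqref{eq:step} is controlled by the integral of $M_{\vec p}(f_0,f_1,f_2)$ over $I\setminus\bigcup\mathcal J(I)$.

Start from $I=[0,2^n)$ and $I=[-2^n,0)$, and iterate over the selected intervals. The sets $I\setminus\bigcup\mathcal J(I)$ that arise are disjoint. The regions in \eqref{eq:step} cover the two initial strips, because the lengths at least halve at each step. Summing, letting $n\to\infty$, and using Lemma \ref{lem:rep} with $\prod_u\|f_u\|_{X_u}\le M_{\vec p}(f_0,f_1,f_2)$ completes the proof.
\end{proof}

\subsection{$L^q$ bounds}

\begin{proof}[Proof of Theorem \ref{thm:Lq}]
Choose $1/p_j\in(\max(1/q_j,1/s_j,1/2),1)$ with $\sum_j1/p_j<2$, so that Theorem \ref{thm:sparse} applies. If $q>1$, the claim follows from duality, H\"older's inequality, and the maximal theorem.

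Let $q\le1$, and suppose that $f_u,f_v\ne0$. The function
\[
\mathsf m(x):=\sup_{I\ni x}\langle f_u\rangle_{I,p_u}\langle f_v\rangle_{I,p_v}
\]
is continuous and strictly positive, and $\|\mathsf m\|_{L^q}\lesssim\|f_u\|_{L^{q_u}}\|f_v\|_{L^{q_v}}$. Suppose that $f_w\in C_c^\infty(\R;X_w)$ has $\|f_w\|_{X_w}\le\mathsf m^{q-1}$. Then $\|f_w\|_{X_w}\le(\langle f_u\rangle_{I,p_u}\langle f_v\rangle_{I,p_v})^{q-1}$ on each interval $I$, and so $M_{\vec p}(f_0,f_1,f_2)\le\mathsf m^q$. Taking the supremum over such $f_w$ in Theorem \ref{thm:sparse} gives
\[
\int_\R\|B_w(f_u,f_v)\|_{X_w^*}\,\mathsf m^{q-1}\lesssim\int_\R\mathsf m^q .
\]
By H\"older's inequality, $\int\|B_w(f_u,f_v)\|_{X_w^*}^q\lesssim\int\mathsf m^q$.
\end{proof}

\section{Appendix: Multipliers of bounded $r$-variation}\label{sec:mult}

The distinctness of the $\beta_u$ played no part in Sections \ref{sec:outer} and \ref{sec:emb}, or in Proposition \ref{prop:forest}. Here we use these results with $\alpha_0=1$, $\alpha_1=-1$, $\beta_0=\beta_1=0$, $\Theta=10$, and $b=2^{-8}$. Choose $\phi^0=\phi^1=\phi$ with $\widehat\phi$ real and even, such that $\varphi:=\widehat\phi^{\,2}$ has integral $1$. Note that $\varphi$ is supported in $(-1/4,1/4)$.

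\begin{lem}\label{lem:interval}
For every bounded open interval $\omega$ there is a function $G_\omega(\eta,t)$ with $|G_\omega|\lesssim1$, vanishing unless $t\dist(\eta,\R\setminus\omega)\in[1/2,10]$, such that
\[
\1_\omega(\xi)=\int_0^\infty\!\!\int_\R G_\omega(\eta,t)\varphi(t(\xi-\eta))\dd\eta\dd t\qquad\forall\xi\notin\partial\omega .
\]
\end{lem}

\begin{proof}
Let $\chi(v):=\int_{-\infty}^{v-1}\varphi$, $\Phi:=\chi*\varphi$, and $\psi(v):=(2v-1)\varphi(v-1)$. Then $v\Phi'(v)=\psi*\varphi(v)$. For $\omega=(a,a')$ put
\[
m_t(\xi):=\Phi(t(\xi-a))+\Phi(t(a'-\xi))-1 .
\]
Both $m_t$ and $t\partial_tm_t$ have the form $t\int g(\eta,t)\varphi(t(\xi-\eta))\dd\eta$, with
\[
g=\chi(t(\eta-a))+\chi(t(a'-\eta))-1\quad\text{and}\quad g=\psi(t(\eta-a))+\psi(t(a'-\eta))
\]
respectively. Now average the identity $\1_\omega=m_{t_0}+\int_{t_0}^\infty\partial_tm_t\dd t$ over $t_0\in[10/|\omega|,20/|\omega|]$ with respect to $\mathrm{d}t_0/t_0$.
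\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
By duality we may assume that $s\le2$. First let $m=\sum_{j=1}^Kc_j\1_{\omega_j}$, with disjoint bounded open intervals $\omega_j$ and $|c_j|\le1$. Put $G(y,\eta,t):=\sum_jc_jG_{\omega_j}(\eta,t)$. By Lemma \ref{lem:interval} and Fourier inversion,
\[
\int_\R\tau\big((T_mf_0)f_1\big)=\int_0^\infty\!\!\int_\R\int_\R G\,\tau(\Emb_0[f_0]\Emb_1[f_1])\dd y\dd\eta\dd t .
\]
Within any strip $D(I)$, the set $\{G\ne0\}$ is covered by the at most $2K$ trees over $I$ whose top frequencies are the endpoints of the $\omega_j$.

If $T=T(I,\xi)$ and $G\ne0$ at a point of $T^0=T^1$, then $\xi$ lies in some $\omega_j$ and $t\dist(\xi,\R\setminus\omega_j)\in[1/4,11]$. Hence a fixed multiple $w$ of $|G|$ is a Carleson weight for both $u=0$ and $u=1$. By \eqref{eq:wtree}, $w$ is admissible, with $k=w^{1/2}|F|$ in (G2).

For exponents as in \eqref{eq:exps} and functions normalised as in Proposition \ref{prop:local}, apply Proposition \ref{prop:forest} with $E=\bigcup_{u=0}^1\{M(\|f_u\|_{X_u}^{p_u})>\lambda\}$. This gives the analogue of Proposition \ref{prop:local} for $|G\,\tau(\Emb_0[f_0]\Emb_1[f_1])|$, with constant $K^{1/p_0+1/p_1-1+\eps}$. The iteration in the proof of Theorem \ref{thm:sparse} then yields
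\[
\Big|\int_\R\tau\big((T_mf_0)f_1\big)\Big|\lesssim K^{\frac1{p_0}+\frac1{p_1}-1+\eps}\int_\R\sup_{I\ni x}\langle f_0\rangle_{I,p_0}\langle f_1\rangle_{I,p_1}\dd x .
\]
Take $p_0$ just below $\min(q,s)$, $p_1$ just below $\min(q',2)$, and $\eps$ small. By the hypothesis on the exponents and the maximal theorem, $T_m$ has norm $\lesssim K^\vartheta$ on $L^q(\R;L^s(\M))$ for some $\vartheta<1/r$. Testing on functions with compact Fourier support extends this bound to step functions with unbounded steps.

Finally, if $\|m\|_{V^r}\le1$, then $m=\sum_{n\ge0}m_n$ almost everywhere, where $m_n$ is a step function with $O(2^n)$ steps and $\|m_n\|_\infty\lesssim2^{-n/r}$. This is the decomposition used in \cite{CRS}. It is obtained by cutting the line each time the $r$th power of the variation grows by $2^{-n}$, and taking differences of the resulting approximations. Since $\sum_n2^{n(\vartheta-1/r)}<\infty$, the theorem follows.
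\end{proof}

\end{document}
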